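\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Clq}{\mathsf{Clique}_{k,n}}
\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\size}{\operatorname{size}}

\title{Exhaustive Search for Cliques Is Essentially Optimal\\ for Monotone Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The monotone circuit complexity of finding a $k$-clique in an $n$-vertex graph is known to be $n^{\Theta(k)}$ for $k\le n^{1/2-\delta}$, and the known lower bounds stop at $\exp(n^{1/2+o(1)})$. We determine this complexity, including the leading constant in the exponent, for every $2\le k=o(n)$: it is $\binom nk^{1\pm o(1)}$. For all $2\le k\le n/2$ it is $\binom nk^{\Theta(1)}$. We also prove the monotone form of the Strong Exponential Time Hypothesis: deciding $\ell$-CNFs in $N$ variables requires monotone circuits of size $2^{(1-O(\log \ell/\ell))N}$. Both results follow from a lifting theorem that keeps the optimal exponent even for gadgets of constant size, and both hold for monotone real circuits. The main tool is a replacement for the robust sunflower lemma, in which the core prescribes the colours of vertices under a random colouring and leaves the vertices themselves free.
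\end{abstract}

\tableofcontents

\section{Introduction}

A monotone circuit builds a Boolean function from its variables using only $\mathsf{AND}$ and $\mathsf{OR}$ gates. The standard test case for this model is $\Clq$, which decides whether a graph on $n$ vertices has $k$ pairwise adjacent vertices. Trying every $k$-set gives a monotone circuit of size $O(k^2\binom nk)$. The basic question is whether, for some $k$, monotone circuits can do substantially better.

Razborov~\cite{Raz85} proved a lower bound of $n^{\Omega(k)}$ for $k\le\log n$. Alon and Boppana~\cite{AB87} obtained $n^{(1-o(1))k}$ for $k=o(\log n)$, and $n^{\Omega(\sqrt k)}$ for $k$ up to about $n^{2/3}$. More than thirty years later, Cavalar, Kumar and Rossman~\cite{CKR22} used a variant of robust sunflowers to prove $n^{\Omega(\delta^2k)}$ for $k\le n^{1/3-\delta}$. B{\l}asiok and Meierh\"ofer~\cite{BM25} and de Rezende and Vinyals~\cite{dRV25} extended the bound $n^{\Omega(k)}$ to $k\le n^{1/2-\delta}$. For linear $k$, a theorem of Rao on matchings gives $2^{\Omega(\sqrt n)}$ (see~\cite{And26}). These results leave two gaps. None of them exceeds $\exp(n^{1/2+o(1)})$, and for $k=n^{\Omega(1)}$ none of them reaches the exponent of exhaustive search.

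We close both gaps (Section~\ref{sec:clique}).

\begin{theorem}\label{thm:clique}
There is a constant $B$ such that the following holds for all $2\le k\le n/4$. If a monotone circuit accepts every $n$-vertex graph with a $k$-clique and rejects every $(k-1)$-colourable one, then its size is at least
\[
\binom nk\Big/\Big(\log\frac nk\Big)^{Bk}.
\]
\end{theorem}

\begin{corollary}\label{cor:clique}
The monotone circuit complexity of $\Clq$ is $\binom nk^{1\pm o(1)}$ whenever $2\le k=o(n)$. It is $\binom nk^{\Theta(1)}$ for all $2\le k\le n/2$.
\end{corollary}

The same method applies to satisfiability (Section~\ref{sec:sat}). The monotone function $\mathsf{Unsat}_{\ell,N}$ has one input bit for each clause of width at most $\ell$ in $N$ variables. It outputs $1$ if the selected clauses are jointly unsatisfiable.

\begin{theorem}\label{thm:seth}
For all large $\ell$ and all $N\ge\ell^2$, monotone circuits for $\mathsf{Unsat}_{\ell,N}$ have size at least $2^{(1-O(\log\ell/\ell))N}$.
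\end{theorem}

Thus the Strong Exponential Time Hypothesis is true for monotone circuits. This is a statement about monotonicity and is not evidence for the unrestricted hypothesis, against which subexponential algorithms have recently been reported (see~\cite{MIT26}). We also prove the monotone $t$-Orthogonal Vectors conjecture in logarithmic dimension for every $t$ (Theorem~\ref{thm:ov}). Choudhury, Limaye, Sreenivasaiah and Srinivasan~\cite{CLSS26} proved it for $t=2$, and for larger $t$ in much higher dimension.

All our lower bounds hold for monotone real circuits as well. They are derived from one lifting theorem (Theorem~\ref{thm:lift}), which is proved from first principles.

\subsection{Monotone circuit lower bounds and cores}

Split the vertices into $k$ blocks of size $q=n/k$, and view a clique as a point of $[q]^k$. Razborov's approximation method replaces the set of cliques accepted by a gate with a union of large subcubes. Robust sunflowers, introduced by Rossman~\cite{Ros14}, supply these subcubes as their cores. The best robust sunflower bounds, which go back to Alweiss, Lovett, Wu and Zhang~\cite{ALWZ21}, lose a factor of $\log(1/\varepsilon)$ per coordinate, where $\varepsilon$ is the permitted error. A lower bound of $q^k$ needs $\varepsilon\le q^{-k}$, so the loss exceeds $k$ per coordinate. It can be afforded only if $q>k$, that is, if $k<\sqrt n$.

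Lifting theorems meet the same obstacle. The dag-like lifting theorem of Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS20} and its sunflower versions~\cite{LMMPZ22,dRV25} need $q$ to grow polynomially with $k$. The version with optimal exponent, due to de Rezende, Fleming, Janett, Nordstr\"om and Pang~\cite{dRFJNP25}, needs $q$ to be a large power of $k$. Beame and Koroth~\cite{BK23} showed that the natural disperser statement behind these proofs fails for very small $q$.

We look for subcubes in a different space. Colour each block at random with $r$ colours. A set $A\subseteq[q]^k$ then has a \emph{shadow} in $[r]^k$, consisting of the colour patterns of its points. Our main lemma (Lemma~\ref{lem:core}) says that we can discard a $(r\log q)^{O(k)}q^{-s-1}$ fraction of $[q]^k$, independently of the colouring, so that the following holds with probability $1-q^{-\Omega(k)}$:
\begin{quote}
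the pattern of each remaining point of $A$ lies in a subcube of codimension at most $s$ that is contained in the shadow of $A$.
\end{quote}
The error is exponentially small in $k$, yet the loss per coordinate does not depend on $k$. This is possible because the fixed coordinates may depend on the colouring, and because only their colours are fixed. A second, deterministic lemma (Lemma~\ref{lem:cube}) finds subcubes in dense sets of negative inputs. Together the two lemmas bound the error made at a gate.

Several ingredients come from earlier work. The framework combines the approximation method~\cite{Raz85} with the lifted functions of~\cite{GGKS20}, and the route from the pigeonhole principle to cliques follows~\cite{dRV25}. Counting with a planted point, and letting the core depend on the random set, are in the spirit of~\cite{ALWZ21,PP24}. The amplification by independent samples resembles that of Bollob\'as and Thomason~\cite{BT87}. Lemma~\ref{lem:php} adapts an argument of Feldman, Friedman and Pippenger~\cite{FFP88}.

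\subsection{Preliminaries}

Logarithms are binary, and random objects are printed in bold. The \emph{density} of a subset of a finite set is its measure under the uniform distribution. We write $x_I$ for the restriction of $x$ to the coordinates in $I$, and we use $x_{<i}$ and $x_{\le i}$ for prefixes. We put $\R_\bot=\R\cup\{-\infty\}$ and $\max\emptyset=-\infty$.

A \emph{monotone real circuit}~\cite{Pud97} is a directed acyclic graph whose sources are labelled by variables or real constants. Every other node is a \emph{gate}, which applies a nondecreasing function $\phi:\R^2\to\R$ to its two predecessors. The \emph{size} is the number of nodes. A Boolean input is \emph{accepted} if the output is at least $1$, and \emph{rejected} if it is at most $0$. Monotone Boolean circuits are the special case $\phi\in\{\min,\max\}$.

The \emph{dual} of a Boolean function $f$ is $e\mapsto 1-f(\bar e)$, where $\bar e$ is the complement of $e$. Replacing each gate $\phi(a,b)$ by $1-\phi(1-a,1-b)$ and each constant $c$ by $1-c$ shows that $f$ and its dual have the same complexity.

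\section{Lifted constraint systems}\label{sec:lift}

In this section we turn a constraint system that cannot be refuted locally into a hard monotone function. Given a small circuit for this function, we attach an \emph{approximator} to each node and show that:
\begin{itemize}
\item on almost all negative inputs, the approximator of every node is at most the true value of that node (Lemmas~\ref{lem:source} and~\ref{lem:gate});
\item the approximator of the output accepts a noticeable fraction of the negative inputs (Lemma~\ref{lem:output}).
\end{itemize}
The circuit must then accept a negative input.

\subsection{The function}

A \emph{system} $F$ on $k$ variables over $\Z_\sigma$, where $\sigma\ge2$, consists of a family $\calS$ of nonempty subsets of $[k]$ and a relation $R_S\subseteq\Z_\sigma^S$ for each $S\in\calS$. It is \emph{unsatisfiable} if no $z\in\Z_\sigma^k$ has $z_S\in R_S$ for all $S$. The following notion is standard~\cite{AD08}.

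\begin{definition}[Strategy]
A \emph{strategy of width $w$} for $F$ is a nonempty family $\calH$ of partial assignments, each defined on at most $w$ variables, such that:
\begin{enumerate}
\item if $z\in\calH$ is defined on all of $S\in\calS$, then $z_S\in R_S$;
\item every restriction of a member of $\calH$ is in $\calH$;
\item a member of $\calH$ defined on fewer than $w$ variables can be extended, within $\calH$, to any further variable.
\end{enumerate}
\end{definition}

For $q\ge2$, introduce a Boolean variable $e_{S,a}$ for each $S\in\calS$ and $a\in[q]^S$, and define
\[
\Sat_{F,q}(e)=\bigvee_{x\in[q]^k}\ \bigwedge_{S\in\calS}e_{S,x_S}.
\]

\subsection{Test inputs}

For $x\in[q]^k$, the \emph{positive input} $P_x$ sets $e_{S,a}=1$ exactly when $a=x_S$. For a tuple $y$ of maps $y_1,\dots,y_k:[q]\to\Z_\sigma$, the \emph{negative input} $N_y$ sets $e_{S,a}=1$ exactly when $(y_i(a_i))_{i\in S}\in R_S$. We have $\Sat_{F,q}(P_x)=1$, and if $F$ is unsatisfiable then $\Sat_{F,q}(N_y)=0$. A circuit \emph{separates the test inputs} if it accepts every $P_x$ and rejects every $N_y$.

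\begin{theorem}[Lifting]\label{thm:lift}
Let $F$ be a system on $k$ variables over $\Z_\sigma$ with a strategy of width $w<k$. Let $q\ge2$ and $L=\lceil\log q\rceil$. Every monotone real circuit that separates the test inputs has size at least
\[
\frac{q^{\,w+1}}{(2^{19}\sigma^6L^{10})^k}.
\]
\end{theorem}

No relation between $q$ and $k$ is assumed. In particular, $q$ may stay constant as $k$ grows.

\begin{remark}[Choice of parameters]\label{rk:par}
Until the end of Section~\ref{sec:lift} we fix $F$, its strategy $\calH$, a separating circuit $C$, and
\[
j=\lfloor k/L\rfloor,\qquad s=w-j,\qquad M=8\sigma L^2,\qquad \Gamma=[M]\times\Z_\sigma,\qquad r=|\Gamma|=8\sigma^2L^2 .
\]
We will use repeatedly that $q^j\le2^k$ and $L(j+1)>k$. If $s<0$ or $q\le r$, the bound in Theorem~\ref{thm:lift} is at most $1$. The theorem also holds if $\size(C)>q^k$. We therefore assume
\[
0\le s<k,\qquad r<q,\qquad \size(C)\le q^k .
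\]
\end{remark}

\subsection{Cores}

We call the elements of $\Gamma$ \emph{colours}, and the pairs $(i,a)\in[k]\times[q]$ \emph{cells}. A \emph{partial colouring} $V$ is a tuple of partial maps $V_i:[q]\to\Gamma$. If all cells $(i,x_i)$ of a point $x\in[q]^k$ are coloured, we write $V(x)=(V_i(x_i))_i\in\Gamma^k$. The \emph{shadow} of a function $h:[q]^k\to\R_\bot$ is
\[
h^V(u)=\max\{h(x):V(x)=u\},\qquad u\in\Gamma^k .
\]

\begin{definition}[Core]
Suppose $V(x)$ is defined. A set $I\subseteq[k]$ is a \emph{core of $x$ for $h$ under $V$} if $h^V(u)\ge h(x)$ for every $u\in\Gamma^k$ with $u_I=V(x)_I$. The core is \emph{small} if $|I|\le s$.
\end{definition}

Colouring more cells can only increase the shadow, so it preserves cores.

\begin{lemma}[Core lemma]\label{lem:core}
For every $h:[q]^k\to\R_\bot$ there is a set $E(h)\subseteq[q]^k$ with
\[
|E(h)|\le(360\,r^3L^4)^k\,q^{k-s-1}
\]
and the following property. If $x\notin E(h)$ and $\bm\pi$ is a uniformly random colouring of all cells, then $x$ has a small core for $h$ under $\bm\pi$ with probability at least $1-q^{-3k}$.
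\end{lemma}

The proof is postponed to Section~\ref{sec:coreproof}.

\subsection{Subcubes in dense sets}

Our negative inputs will be indexed by the set $\Omega=(\Z_\sigma^M)^k$. We view $\beta\in\Omega$ as a tuple of arrays $\beta_i:[M]\to\Z_\sigma$. The next lemma is of Sauer--Shelah type. It says that from a dense set of such tuples we can read one entry per array and see a large subcube.

\begin{lemma}[Dense sets project onto subcubes]\label{lem:cube}
Let $Y\subseteq\Omega$ have density greater than $q^{-7k}$. Then there are $\xi\in[M]^k$, a set $J\subseteq[k]$ with $|J|\le j$, and values $(b_i)_{i\in J}$ with the following property. For every extension of these values to $b\in\Z_\sigma^k$, some $\beta\in Y$ satisfies $\beta_i(\xi_i)=b_i$ for all $i$.
\end{lemma}

\begin{proof}
Fix $\beta\in Y$. For $i=k,\dots,0$ we define a set $Y_i\subseteq(\Z_\sigma^M)^i$ containing $\beta_{\le i}$, starting with $Y_k=Y$. Given $Y_i$, write
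\[
Y_i(v)=\{c\in\Z_\sigma^M:(v,c)\in Y_i\},\qquad Y_i(v;\mu)=\{c(\mu):c\in Y_i(v)\}\quad(\mu\in[M]).
\]
\begin{itemize}
\item If $Y_i(\beta_{<i};\mu)=\Z_\sigma$ for some $\mu$, let $\xi_i$ be the least such $\mu$. Put $Y_{i-1}=\{v:Y_i(v;\xi_i)=\Z_\sigma\}$.
\item Otherwise add $i$ to $J$, and let $\xi_i=1$ and $b_i=\beta_i(1)$. Put $Y_{i-1}=\{v:b_i\in Y_i(v;1)\}$. In this case $|Y_i(\beta_{<i})|\le(\sigma-1)^M$, because a value is missed in every entry.
\end{itemize}
In both cases $\beta_{<i}\in Y_{i-1}$, so $Y_0$ contains the empty tuple. Given an extension $b$ of $(b_i)_{i\in J}$, we can now choose $\beta'_1,\dots,\beta'_k$ in this order so that $\beta'_{\le i}\in Y_i$ and $\beta'_i(\xi_i)=b_i$. It remains to find a starting point $\beta$ with $|J|\le j$.

The record $(\xi,J,(b_i)_{i\in J})$ takes at most $(M+\sigma)^k\le q^k$ values, and it determines all the sets $Y_i$. Count the $\beta$ with a given record by choosing $\beta_1,\dots,\beta_k$ in order. For $i\in J$ there are at most $(\sigma-1)^M$ choices for $\beta_i$. Hence the $\beta\in Y$ with $|J|\ge j+1$ have density at most
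\[
q^k(1-1/\sigma)^{M(j+1)}\le q^ke^{-8L^2(j+1)}\le q^ke^{-8Lk}\le q^{-7k}.
\]
So some $\beta\in Y$ has $|J|\le j$.
\end{proof}

\subsection{Trimmed gates}

For $h:[q]^k\to\R_\bot$, the \emph{trimmed} function $h^\circ$ equals $-\infty$ on $E(h)$ and equals $h$ elsewhere. We extend each gate function $\phi$ to $\R_\bot^2$ by giving it the value $-\infty$ whenever an argument is $-\infty$. The extension is still nondecreasing.

To each node $g$ of $C$ we attach a function $h_g:[q]^k\to\R_\bot$:
\[
h_g(x)=\begin{cases}
g(P_x)&\text{if $g$ is a source},\\
\phi\big(h_{g_1}^\circ(x),h_{g_2}^\circ(x)\big)&\text{if }g=\phi(g_1,g_2).
\end{cases}
\]
Let $E=\bigcup_gE(h_g)$. By induction on the circuit,
\begin{equation}\label{eq:pos}
h_g(x)=g(P_x)\qquad\text{for all nodes $g$ and all }x\notin E.
\end{equation}

The functions $h_g$ do not depend on any colouring, and there are at most $q^{2k}$ pairs $(g,x)$. By Lemma~\ref{lem:core} and a union bound, we can fix a colouring $\pi$ of all cells such that
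\begin{equation}\label{eq:pi}
\text{for every node $g$, every $x\notin E(h_g)$ has a small core for $h_g$ under $\pi$.}
\end{equation}

\subsection{The approximators}

Each $\beta\in\Omega$ assigns to the colour $(\mu,\alpha)\in\Gamma$ in block $i$ the value
\[
\beta_i[\mu,\alpha]=\beta_i(\mu)+\alpha\in\Z_\sigma .
\]
We write $N_\beta$ for the negative input $N_y$ with $y_i(a)=\beta_i[\pi_i(a)]$.

A \emph{term} is an element $\tau\in\Gamma^I$, where $I\subseteq[k]$ and $|I|\le s$. There are at most $(r+1)^k$ terms. We write $\beta[\tau]$ for the partial assignment $(\beta_i[\tau_i])_{i\in I}$.

\begin{definition}[Approximator]
For a node $g$, a term $\tau\in\Gamma^I$ and $\beta\in\Omega$, let
\[
\val_g(\tau)=\min\{h_g^\pi(u):u\in\Gamma^k,\ u_I=\tau\},\qquad
\tilde g(\beta)=\max\{\val_g(\tau):\beta[\tau]\in\calH\}.
\]
\end{definition}

For a Boolean circuit, $\tilde g(\beta)=1$ means that the shadow of $h_g^{-1}(1)$ contains a subcube of codimension at most $s$ whose fixed colours $\beta$ maps into the strategy. In general, \eqref{eq:pi} says that each $x\notin E(h_g)$ has a set $I$ with
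\begin{equation}\label{eq:term}
|I|\le s\qquad\text{and}\qquad\val_g(\pi(x)_I)\ge h_g(x).
\end{equation}

\begin{lemma}[Sources make no errors]\label{lem:source}
If $g$ is a source, then $\tilde g(\beta)\le g(N_\beta)$ for all $\beta\in\Omega$.
\end{lemma}

\begin{proof}
This is clear for constants. Let $g=e_{S,a}$. Then $\tilde g(\beta)\in\{-\infty,0,1\}$, so we may assume that $\val_g(\tau)=1$ and $\beta[\tau]\in\calH$ for some term $\tau$. Every $u\in\Gamma^k$ extending $\tau$ then has $u_i=\pi_i(a_i)$ for all $i\in S$. Since $r\ge2$, the term $\tau$ is defined on $S$ and takes these values there. As $\beta[\tau]\in\calH$, we get $(\beta_i[\pi_i(a_i)])_{i\in S}\in R_S$. Thus $g(N_\beta)=1$.
\end{proof}

\begin{lemma}[Gates make few errors]\label{lem:gate}
If $g=\phi(g_1,g_2)$, then the set of $\beta\in\Omega$ with
\[
\tilde g(\beta)>\phi\big(\tilde g_1(\beta),\tilde g_2(\beta)\big)
\]
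has density at most $q^{-3k}$.
\end{lemma}

\begin{proof}
Classify these $\beta$ according to a term $\tau$ attaining the maximum in $\tilde g(\beta)$, the assignment $z=\beta[\tau]$, and the values $\theta_1=\tilde g_1(\beta)$ and $\theta_2=\tilde g_2(\beta)$. There are at most $(r\sigma+1)^k(r+1)^{2k}\le q^{4k}$ classes. If the lemma fails, some class $Y$ has density greater than $q^{-7k}$. Let $\tau,z,\theta_1,\theta_2$ be its data, and let $I$ be the domain of $\tau$. Then
\[
z\in\calH\qquad\text{and}\qquad\val_g(\tau)>\phi(\theta_1,\theta_2).
\]
Apply Lemma~\ref{lem:cube} to $Y$, obtaining $\xi$, $J$ and $(b_i)_{i\in J}$. Since $|I\cup J|\le s+j=w$, we can extend $z$ within $\calH$ to the domain $I\cup J$. We call the extension $z$ as well.

\emph{Choosing a positive input.} Define $u\in\Gamma^k$ by
\[
u_i=\begin{cases}
\tau_i&\text{if }i\in I,\\
(\xi_i,\ z_i-b_i)&\text{if }i\in J\setminus I,\\
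(\xi_i,\ 0)&\text{otherwise.}
\end{cases}
\]
Since $u$ extends $\tau$, we have $h_g^\pi(u)>\phi(\theta_1,\theta_2)$. Hence some $x$ with $\pi(x)=u$ satisfies
\[
\phi\big(h_{g_1}^\circ(x),h_{g_2}^\circ(x)\big)>\phi(\theta_1,\theta_2).
\]
As $\phi$ is nondecreasing, one of its arguments is strictly larger on the left. By symmetry, say $h_{g_1}^\circ(x)>\theta_1$. In particular $x\notin E(h_{g_1})$. By \eqref{eq:term} there is a set $I'$ with $|I'|\le s$ and $\val_{g_1}(u_{I'})>\theta_1$.

\emph{Choosing a negative input.} Restrict $z$ to $I'\cap(I\cup J)$, and extend the result to some $z'\in\calH$ with domain $I'$. Extend $(b_i)_{i\in J}$ to $b\in\Z_\sigma^k$ so that $b_i=z'_i$ for $i\in I'\setminus(I\cup J)$. By Lemma~\ref{lem:cube}, some $\beta\in Y$ has $\beta_i(\xi_i)=b_i$ for all $i$. For this $\beta$:
\begin{itemize}
\item if $i\in I$, then $\beta_i[u_i]=z_i$ by the definition of the class $Y$;
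\item if $i\in J\setminus I$, then $\beta_i[u_i]=b_i+(z_i-b_i)=z_i$;
\item if $i\in I'\setminus(I\cup J)$, then $\beta_i[u_i]=b_i=z_i'$.
\end{itemize}
So $\beta[u_{I'}]=z'\in\calH$, and therefore $\tilde g_1(\beta)\ge\val_{g_1}(u_{I'})>\theta_1$. This contradicts $\beta\in Y$.
\end{proof}

Note that the strategy is never applied to $I\cup I'$, which could have $2s$ elements. This is why no factor of $2$ is lost in the exponent.

\subsection{The lower bound}

\begin{lemma}[The output approximator accepts often]\label{lem:output}
Let $g$ be the output of $C$. If $E\ne[q]^k$, then $\{\beta:\tilde g(\beta)\ge1\}$ has density at least $\sigma^{-k}$.
\end{lemma}

\begin{proof}
Take $x\notin E$. By \eqref{eq:pos} we have $h_g(x)\ge1$, so by \eqref{eq:term} some term $\tau\in\Gamma^I$ has $\val_g(\tau)\ge1$. Since $|I|\le w$, the strategy has a member with domain $I$. For a uniformly random $\bm\beta$, the assignment $\bm\beta[\tau]$ is uniform in $\Z_\sigma^I$. It therefore lies in $\calH$ with probability at least $\sigma^{-k}$.
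\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The error sets of Lemma~\ref{lem:gate} have total density at most $q^k\cdot q^{-3k}<\sigma^{-k}$. For $\beta$ outside all of them, Lemma~\ref{lem:source} and induction give $\tilde g(\beta)\le g(N_\beta)$ at every node. At the output this gives $\tilde g(\beta)\le0$. By Lemma~\ref{lem:output} we must have $E=[q]^k$. Hence
\[
q^k\le\size(C)\cdot(360\,r^3L^4)^kq^{k-s-1}.
\]
Since $q^{s+1}\ge q^{w+1}/2^k$ and $720\,r^3L^4\le2^{19}\sigma^6L^{10}$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:core} (Core lemma)}\label{sec:coreproof}

We first show that a sparse random colouring gives a small core to most points, and then amplify the probability. Let
\[
m=3L,\qquad p=\frac1{rm},\qquad K=\Big\lceil\frac{L^2+\ln r}p\Big\rceil .
\]
Let $\bm V$ be the partial colouring in which every cell, independently, receives each of the $r$ colours with probability $p$ and is otherwise left blank. Fix a colour $\gamma_0$ and put $u^0=(\gamma_0,\dots,\gamma_0)$. For $x\in[q]^k$, let
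\[
f(x)=\Pr\big[\,x\text{ has no small core for $h$ under }\bm V\ \big|\ \bm V(x)=u^0\,\big].
\]

\begin{lemma}[Sparse colourings]\label{lem:sparse}
We have $\sum_xf(x)\le(10K/p)^kq^{k-s-1}$.
\end{lemma}

\begin{proof}
\emph{Constructing a core.} Fix $x$ and $V$ with $V(x)=u^0$. For $i=k,\dots,0$ we define a function $h_i:[q]^i\to\R_\bot$, starting with $h_k=h$, and we build a set $I\subseteq[k]$ along the way. Given $h_i$, put
\[
H_i(v,\gamma)=\max\{h_i(v,a):V_i(a)=\gamma\},\qquad
A_i=\{a\in[q]:h_i(x_{<i},a)\ge h_i(x_{\le i})\}.
\]
\begin{itemize}
\item If $V_i$ takes all $r$ colours on $A_i$, let $h_{i-1}(v)=\min_{\gamma\in\Gamma}H_i(v,\gamma)$.
\item Otherwise add $i$ to $I$, and let $h_{i-1}(v)=H_i(v,\gamma_0)$.
\end{itemize}
In both cases $h_{i-1}(x_{<i})\ge h_i(x_{\le i})$; in the second case this holds because $V_i(x_i)=\gamma_0$. Thus the constant $h_0$ is at least $h(x)$.

We claim that $I$ is a core of $x$. We may assume $h(x)>-\infty$. Let $u\in\Gamma^k$ satisfy $u_i=\gamma_0$ for all $i\in I$. Then $h_{i-1}(v)\le H_i(v,u_i)$ for all $i$ and $v$. So we can choose $x'_1,\dots,x'_k$ in this order with $V_i(x'_i)=u_i$ and $h_i(x'_{\le i})\ge h(x)$. This gives $h^V(u)\ge h(x)$, as claimed.

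Let $T=\{i:|A_i|\le K\}$. If $x$ has no small core, then $|I|\ge s+1$. In that case
\[
\text{(a)}\quad |I\setminus T|\ge j+1\qquad\text{or}\qquad\text{(b)}\quad|T|\ge s+1-j .
\]

\emph{Case (a).} Fix $x$, condition on $\bm V(x)=u^0$, and reveal $\bm V_k,\bm V_{k-1},\dots$ in turn. The set $A_i$ is known before $\bm V_i$ is revealed. If $|A_i|>K$, then $A_i$ has at least $K$ elements other than $x_i$. The probability that $\bm V_i$ misses a colour on $A_i$ is then at most
\[
r(1-p)^K\le e^{-L^2}\le q^{-L}.
\]
Taking a union bound over sets of $j+1$ indices, we see that (a) has probability at most $2^kq^{-L(j+1)}\le2^kq^{-k}$. So it contributes at most $2^k$ to $\sum_xf(x)$.

\emph{Case (b).} This time we fix $V$ and count points $x$. The functions $h_0,\dots,h_k$ are determined by $V$ and $I$ alone. For a given prefix $v$, at most $K$ values $a$ satisfy
\[
|\{a':h_i(v,a')\ge h_i(v,a)\}|\le K,
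\]
because all such values lie in the set belonging to the one with the least $h_i(v,a)$. Choosing $x_1,\dots,x_k$ in order, we conclude that at most $K^{|T|}q^{k-|T|}$ points $x$ produce a given pair $(I,T)$. So the number of $x$ with $V(x)=u^0$ that satisfy (b) is at most
\[
4^kK^kq^{k-s-1+j}\le(8K)^kq^{k-s-1}.
\]
Since $\Pr[\bm V(x)=u^0]=p^k$ for every $x$, case (b) contributes at most $(8K/p)^kq^{k-s-1}$ to $\sum_xf(x)$.

Adding the two contributions and using $s+1\le k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $E(h)=\{x:f(x)>2^{-k}\}$. By Lemma~\ref{lem:sparse}, $|E(h)|\le(20K/p)^kq^{k-s-1}$. Moreover $K\le rm(L^2+r)\le2r^2mL^2$, so $20K/p\le360\,r^3L^4$.

Fix $x\notin E(h)$. Permuting the colours separately in each block changes neither the distribution of $\bm\pi$ nor the cores of $x$. We may therefore condition on $\bm\pi(x)=u^0$.

Let $\lambda$ be a map assigning a \emph{layer} in $[m]$ to each cell that is not a cell of $x$. For $d\in[m]$, let $\bm\pi^{\lambda,d}$ be obtained from $\bm\pi$ by erasing all colours except those on the cells of $x$ and on layer $d$. Let $f_d(\lambda)$ be the probability that $x$ has no small core under $\bm\pi^{\lambda,d}$. For fixed $\lambda$ these $m$ partial colourings are independent, and a core under any of them is a core under $\bm\pi$. Hence, for every $\lambda$,
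\[
\Pr[\,x\text{ has no small core under }\bm\pi\,]\le\prod_{d=1}^mf_d(\lambda)\le\Big(\frac1m\sum_{d=1}^mf_d(\lambda)\Big)^m .
\]
If $\bm\lambda$ is uniformly random, then each $\bm\pi^{\bm\lambda,d}$ is distributed as $\bm V$ conditioned on $\bm V(x)=u^0$. So $f_d(\bm\lambda)$ has expectation $f(x)\le2^{-k}$, and for some $\lambda$ the average on the right is at most $2^{-k}$. The failure probability is thus at most $2^{-km}\le q^{-3k}$.
\end{proof}

\section{Lower bound for $\Clq$}\label{sec:clique}

To get the exponent of exhaustive search from Theorem~\ref{thm:lift}, we need an unsatisfiable system with binary constraints, a small alphabet, and a strategy of width almost $k$. We use the pigeonhole principle on a sparse graph.

\subsection{Pigeonhole systems}

Let $G$ be a bipartite graph between the \emph{pigeons} $[k]$ and the \emph{holes} $[k-1]$, with no isolated pigeon. Let $\sigma\ge2$ be at least the degree of every pigeon. For each pigeon $i$, fix a surjection $\nu_i$ from $\Z_\sigma$ onto the neighbours of $i$. The \emph{pigeonhole system} of $G$ has the constraint
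\[
\nu_i(z_i)\ne\nu_{i'}(z_{i'})
\]
for every pair of pigeons $i\ne i'$ with a common neighbour. It is unsatisfiable.

We use two standard facts about expanders. First, on any number $k$ of vertices one can construct, in polynomial time, a regular multigraph of bounded degree whose nontrivial normalized eigenvalues are bounded away from $1$ in absolute value~\cite{Gol20}. Taking a power brings these eigenvalues below any $\eta\le1/2$, with degree $\eta^{-O(1)}$. Second, by the mixing lemma~\cite{HLW06}, two vertex sets $X,Z$ with no edge between them in such a power satisfy $|X||Z|\le\eta^2k^2$.

\begin{lemma}[Sparse systems of almost full width]\label{lem:php}
There is a constant $c$ such that, for all integers $k\ge2$ and $L\ge8$, some graph $G$ of maximum degree at most $L^c$ has a pigeonhole system with a strategy of width $w$, where $k-1-6k/L\le w<k$.
\end{lemma}

\begin{proof}
It suffices to find a nonempty family of matchings of size at most $w$ that is closed under restriction, and in which a matching of size less than $w$ extends to any further pigeon. The strategy then consists of the partial assignments $z$ for which $i\mapsto\nu_i(z_i)$ belongs to the family. If $k\le L$, take the complete bipartite graph, $w=k-1$, and all matchings.

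Suppose $k>L$. Let $m=\lceil k/L\rceil\le2k/L$ and $w=k-3m$. Take an expander on $[k]$ with $\eta=1/(2L)$. Join pigeon $i$ to those holes that are equal to $i-1$, equal to $i$, or adjacent to $i$ in the expander. The degrees are $L^{O(1)}$, and the graph has two properties.
\begin{enumerate}
\item[(i)] Every proper subset of the pigeons can be matched. Indeed, if $i_0$ is omitted, send $i<i_0$ to $i$ and send $i>i_0$ to $i-1$.
\item[(ii)] Every set of at least $m$ pigeons is adjacent to at least $k-m$ holes. Indeed, $\eta^2k^2<m^2$, so such a set has at most $m-1$ non-neighbours in the expander.
\end{enumerate}

Call a matching \emph{safe} if every set of at most $2m$ unmatched pigeons can be matched to free holes. The empty matching is safe by (i), since $2m<k$. A restriction of a safe matching is safe, because the released pigeons can return to their old holes.

Now consider a safe matching of size less than $w$ and an unmatched pigeon $i$. For a set $X$ of unmatched pigeons, let $\partial X$ be its set of free neighbours. Safety gives $|\partial X|\ge|X|$ whenever $|X|\le2m$. Call $X$ \emph{tight} if $|X|\le2m$ and $|\partial X|=|X|$. By (ii), if $|X|\ge m$ then $|\partial X|>k-m-w=2m$. So tight sets have fewer than $m$ elements. If $X$ and $X'$ are tight, then $|X\cup X'|<2m$ and
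\[
|\partial(X\cup X')|\le|\partial X|+|\partial X'|-|\partial(X\cap X')|\le|X\cup X'|,
\]
so $X\cup X'$ is tight. Consequently, the union $X^*$ of all tight sets avoiding $i$ is tight, and $|X^*|<m$.

Since $|\partial(X^*\cup\{i\})|>|X^*|=|\partial X^*|$, pigeon $i$ has a free neighbour outside $\partial X^*$. Match $i$ to it. Among the sets of remaining pigeons, the tight ones lose no free neighbour and the others lose at most one. By Hall's theorem the new matching is safe. The safe matchings of size at most $w$ therefore form the required family.
\end{proof}

\subsection{The lower bound}

For $q\ge2^8$ and $L=\lceil\log q\rceil$, let $F$ be the pigeonhole system of Lemma~\ref{lem:php}, with $\sigma\le L^c$. We abbreviate $\Sat_{F,q}$ to $\Sat_{k,q}$.

\begin{proposition}\label{prop:hard}
There is a constant $B_0$ such that, for all $k\ge2$ and $q\ge2^8$, every monotone real circuit separating the test inputs of $\Sat_{k,q}$ has size at least $(q/L^{B_0})^k$. The function $\Sat_{k,q}$ has at most $kq^2L^{2c}$ variables.
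\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:lift}, noting that $q^{w+1}\ge q^{k-6k/L}\ge q^k/2^{6k}$. There are at most $kL^{2c}$ constraints, and each contributes $q^2$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Let $q=\lfloor n/k\rfloor$, so that $\binom nk\le(2eq)^k$. Since $\log(n/k)\ge2$, the claimed bound is at most $1$ when $q<2^8$ and $B\ge11$. So assume $q\ge2^8$.

From an input $e$ of $\Sat_{k,q}$ we build a graph $G_e$. Its vertices are the cells $[k]\times[q]$ together with $n-kq$ isolated vertices. There are no edges inside a block. For $i\ne i'$, the pair $\{(i,a),(i',a')\}$ is an edge if $\{i,i'\}$ carries no constraint, or if $e_{\{i,i'\},(a,a')}=1$. Each potential edge is thus a constant or a variable of $\Sat_{k,q}$.

If $e=P_x$, the cells of $x$ form a $k$-clique. If $e=N_y$, then $(i,a)\mapsto\nu_i(y_i(a))$ properly colours $G_e$ with $k-1$ colours. For constrained pairs of blocks this is the definition of $N_y$, and unconstrained pairs of pigeons share no hole.

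A circuit as in the theorem therefore yields a circuit of the same size that separates the test inputs. By Proposition~\ref{prop:hard}, its size is at least $\binom nk/(2eL^{B_0})^k$. As $L\le2\log(n/k)$, the theorem follows for a suitable $B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Exhaustive search gives the upper bounds. Since $\binom nk\ge(n/k)^k$, Theorem~\ref{thm:clique} gives a lower bound of $\binom nk^{1-\varepsilon}$ with
\[
\varepsilon=\frac{B\log\log(n/k)}{\log(n/k)} .
\]
This proves the first statement. It also proves the second when $n/k\ge q_0$, for a constant $q_0\ge4$ large enough that $\varepsilon\le1/2$.

Finally, let $n/q_0<k\le n/2$ with $n$ large, and put $k'=\lfloor n/(2q_0)\rfloor$. Join $k-k'$ fixed vertices to all other vertices. What remains is $\mathsf{Clique}_{k',n'}$ with $n'=n-k+k'\ge q_0k'$. This requires size at least $\binom{n'}{k'}^{1/2}=2^{\Omega(n)}$.
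\end{proof}

\begin{remark}[Cutting planes]
The interpolation theorem of Pudl\'ak~\cite{Pud97} converts a cutting planes refutation of the clique--colouring formula into a monotone real circuit as in Theorem~\ref{thm:clique}. The circuit is larger than the number of lines by a factor of at most $n^{O(1)}$. These refutations therefore need $\binom nk^{1-o(1)}$ lines whenever $k\to\infty$ and $k=o(n)$.
\end{remark}

\begin{remark}[Constant $q$]
If $q$ is a constant with $q\ge2L^{B_0}$, then $\Sat_{k,q}$ has $O(k)$ variables and requires size $2^k$. The bound of Proposition~\ref{prop:hard} is then exponential in the input length, as asked for in~\cite{CKR22}.
\end{remark}

\section{Satisfiability and orthogonal vectors}\label{sec:sat}

In this section $q$ is held constant while $k$ grows. This is what produces clauses of constant width and vectors of logarithmic dimension.

\begin{proof}[Proof of Theorem~\ref{thm:seth}]
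Let $L=\lfloor\ell/2\rfloor$, $q=2^L$ and $k=\lfloor N/L\rfloor$. Take $k$ disjoint blocks of $L$ Boolean variables, and identify the assignments to a block with $[q]$. For each variable $e_{S,a}$ of $\Sat_{k,q}$, there is a clause of width $2L\le\ell$ that is falsified exactly when $x_S=a$. Select this clause if $e_{S,a}=0$, and select no other clauses.

The resulting formula is satisfiable if and only if $\Sat_{k,q}(e)=1$. So the dual of $\Sat_{k,q}$ is a restriction of $\mathsf{Unsat}_{\ell,N}$. By Proposition~\ref{prop:hard}, the size is at least
\[
2^{k(L-B_0\log L)}\ge2^{(N-L)(1-B_0\log L/L)}=2^{(1-O(\log\ell/\ell))N}.\qedhere
\]
\end{proof}

The function $\mathsf{Int}_{t,n,d}$ receives $t$ lists of $n$ vectors in $\{0,1\}^d$. It outputs $1$ if, for every choice of one vector from each list, the chosen vectors have a $1$ in a common coordinate. This is the monotone complement of the $t$-Orthogonal Vectors problem, and exhaustive search computes it in size $O(tdn^t)$.

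\begin{theorem}\label{thm:ov}
For every $t\ge2$ and $\varepsilon\in(0,1)$ there is a constant $D$ such that, for all large $n$ and all $d\ge D\log n$, monotone real circuits for $\mathsf{Int}_{t,n,d}$ have size at least $n^{t-\varepsilon}$.
\end{theorem}

\begin{proof}
We use the split-and-list reduction of Williams~\cite{Wil05}. Fix $q\ge2^8$ with $L^{B_0}\le q^{\varepsilon/(2t)}$. Let $k=t\lfloor\log_qn\rfloor$, and split $[k]$ into $t$ equal groups.

The coordinates are the variables $(S,a)$ of $\Sat_{k,q}$. There are $O_{t,\varepsilon}(\log n)$ of them, and we pad the dimension with zeros. The list of a group $U$ has one vector for each $v\in[q]^U$, with repetitions to reach length $n$. At coordinate $(S,a)$ this vector equals $1-e_{S,a}$ if $v$ agrees with $a$ on $S\cap U$, and it equals $0$ otherwise.

A choice of one vector per list corresponds to a point $x\in[q]^k$. The chosen vectors share a $1$ if and only if $e_{S,x_S}=0$ for some $S$. So a circuit for $\mathsf{Int}_{t,n,d}$ gives one of the same size for the dual of $\Sat_{k,q}$. By Proposition~\ref{prop:hard}, its size is at least
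\[
q^{(1-\varepsilon/(2t))k}\ge(n/q)^{t-\varepsilon/2}\ge n^{t-\varepsilon}.\qedhere
\]
\end{proof}

\section{Further directions}

Theorem~\ref{thm:clique} is tight up to a factor of $(\log(n/k))^{O(k)}$. We do not know whether this factor can be reduced to $2^{O(k)}$, even for triangles. One logarithm seems inherent in our argument, since the error on negative inputs must be below $q^{-k}$ at each gate. Removing it would show that the complexity of $\Clq$ is $\Theta(n/k)^k$.

When $k$ is a constant fraction of $n$, we obtain $2^{\Theta(n)}$ but not the exact base of the exponential. It would be interesting to find this base for $k=n/2$. Similarly, we do not know whether the factor $\log\ell$ in Theorem~\ref{thm:seth} is needed.

Finally, the loss in Theorem~\ref{thm:lift} is exponential in the number of variables, so the theorem is most useful when the width is linear. A version whose loss depends only on the width might give tight bounds for approximating the clique number, sharpening those of~\cite{BM25}.

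\end{document}
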